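\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\HP}{\mathbf{HP}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title[Foliations of positive leafwise scalar curvature]{Existence of foliations of positive leafwise scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed simply connected $n$-manifold and let $F\subseteq TM$ be a plane field of codimension $q$ with trivial normal bundle, where $2\le q\le n/2-8$. We show that $F$ is homotopic to a foliation of positive leafwise scalar curvature if and only if $M$ is non-spin or its $\alpha$-invariant vanishes. This is a converse to Zhang's vanishing theorem, and it extends the Gromov--Lawson--Stolz classification to foliations. The main step is a bordism theorem, valid for leaves of dimension at least six, in every codimension at least two, and for arbitrary fundamental groups and Haefliger structures.
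\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $M$ be a closed connected oriented manifold of dimension $n$, and let $F\subseteq TM$ be an integrable subbundle of rank $p$ and codimension $q=n-p$. A metric $g^F$ on $F$ has a leafwise scalar curvature $k^F$. We call $F$ a \emph{psc foliation} if $k^F>0$ for some $g^F$.

Index theory gives many obstructions to such foliations. Connes \cite{Co} proves that $\widehat{\mathrm A}(M)=0$ if $F$ is psc and spin. Zhang \cite[Theorem 0.1]{Zh} proves that $\alpha(M)\in KO_n$ vanishes if $F$ is psc and $TM$ is spin. Under either spin condition, Su and Wang \cite{SW} bound $\inf(k^F)$ in terms of the $\widehat{\mathrm A}$-cowaist of $(M,F)$, and deduce that infinite $\mathrm K$-cowaist rules out $k^F>0$. For related obstructions, see \cite{BH,Ch,SYi}.

When $F=TM$, one also knows to what extent the obstructions are complete. By the surgery theorem \cite{GL,SY}, the existence of a psc metric is a bordism problem. Gromov--Lawson \cite{GL} and Stolz \cite{St92} solve it for simply connected manifolds of dimension at least five. For foliations, the standard examples come from fiber bundles, group actions and products, and we know of no corresponding existence theory in the literature. In this paper we develop one in codimension at least two.

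\begin{thm}\label{thm:main}
Let $M$ be a closed simply connected $n$-manifold. Let $F\subseteq TM$ be a subbundle of codimension $q\ge2$ with $TM/F$ trivial, and assume $n\ge 2q+16$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $F$ is homotopic to a psc foliation.
\item $M$ carries a Riemannian metric of positive scalar curvature.
\item $M$ is non-spin, or $M$ is spin and $\alpha(M)=0$.
\end{enumerate}
If $M$ is non-spin, it is enough to assume $n\ge 2q+8$.
\end{thm}

The new implication is (iii)$\Rightarrow$(i). It applies to every homotopy class of such plane fields. For example, an oriented closed manifold of dimension $4k+3$ has two independent vector fields \cite{Tho}, and $KO_{4k+3}=0$. Hence \emph{every} closed simply connected manifold of dimension $4k+3\ge23$ has a psc foliation of codimension two.

To state the general results, we use Thurston's formal foliations \cite{Th}. Foliations and Haefliger structures are of class $C^\infty$ and cooriented.

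\begin{defn}
A \emph{formal foliation} of codimension $q$ on a manifold $N$ is a pair $\xi=(\mH,\Phi)$, where $\mH$ is a Haefliger structure of codimension $q$ with normal bundle $\nu$, and $\Phi:TN\to\nu$ is a surjective bundle map. Its plane field is $\ker\Phi$. A \emph{homotopy} is a Haefliger structure on $N\times[0,1]$ with a continuous family of such surjections. We call $\xi$ \emph{positive} if it is homotopic to the formal foliation of a psc foliation.
\end{defn}

A plane field with trivialized normal bundle is a formal foliation, with $\mH$ the constant Haefliger structure.

Let $B$ be a connected CW complex with an oriented vector bundle $\gamma$ of rank $p$ and a Haefliger structure of codimension $q$ with normal bundle $\nu$. Let $\Omega_n(B;\gamma\oplus\nu)$ be the bordism group of closed $n$-manifolds $M$ with a map $f:M\to B$ and a stable isomorphism between $TM$ and $f^*(\gamma\oplus\nu)$. A \emph{$B$-structure} on $M$ is a map $f$ together with an actual isomorphism $TM\cong f^*(\gamma\oplus\nu)$. It determines a bordism class and a formal foliation.

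\begin{thm}\label{thm:bord}
Assume $p\ge6$ and $q\ge2$. Let $M_0$ and $M_1$ be closed $n$-manifolds with $B$-structures having the same class in $\Omega_n(B;\gamma\oplus\nu)$. Suppose that $M_1\to B$ is $2$-connected. If $M_0$ is empty or its formal foliation is positive, then the formal foliation of $M_1$ is positive.
\end{thm}

When the leaves have slightly more than half the dimension, this leads to a homological criterion.

\begin{thm}\label{thm:hom}
Let $\xi$ be a formal foliation of codimension $q\ge2$ on a closed connected oriented $n$-manifold $M$, and put $p=n-q$. Suppose that its Haefliger structure is pulled back by a $2$-connected map $u:M\to P$, where $P$ is a CW complex of finite type with torsion-free integral homology. Then $\xi$ is positive in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M$ is spin, $p\ge q+16$, and $u_*[M]=0$ in $ko_n(P)$.
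\item $w_2(M)$ is nonzero on the kernel of $\pi_2(M)\to\pi_2(P)$, $p\ge q+8$, and $u_*[M]=0$ in $H_n(P;\Z)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Zhang's theorem gives (i)$\Rightarrow$(iii). The equivalence of (ii) and (iii) is the classification of \cite{GL,St92}. For (iii)$\Rightarrow$(i), apply Theorem \ref{thm:hom} with $P$ a point.
\end{proof}

\subsection{A discussion about the hypotheses}

\subsubsection*{Case 1: the codimension is large}
Theorem \ref{thm:bord} has no upper bound on $q$. For instance, let $M$ be simply connected, with a parallelization which is framed null-bordant. Take $B=B\Spin(p)$ with the constant Haefliger structure, and $M_0=\emptyset$. Then, for every $6\le p\le n-2$, the span of the first $p$ vector fields is homotopic to a psc foliation. The inequalities between $p$ and $q$ in Theorem \ref{thm:hom} come only from the comparison of bordism groups in Section \ref{sec:hom}. We do not know whether they can be removed.

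\subsubsection*{Case 2: $M$ is not simply connected}
For plane fields with trivial normal bundle, one can take $P=B\pi_1(M)$ if this space has finite type and torsion-free homology. Suppose in addition that the universal covering of $M$ is non-spin and that $M$ has a psc metric. A recent preprint \cite{OA} shows that $u_*[M]$ then vanishes rationally, and hence integrally. Granting this, every such plane field with $2\le q\le n/2-4$ is homotopic to a psc foliation.

\subsubsection*{Case 3: what is not proved}
For general $P$ we prove that the conditions of Theorem \ref{thm:hom} are sufficient, not that they are necessary. Codimension one is excluded, because we use the relative form of Thurston's theorem without restrictions. Nothing here concerns the question, raised in \cite[Remark 0.3]{Zh}, whether a psc foliation always yields a psc metric.

\section{Proof of Theorem \ref{thm:bord}}\label{sec:bord}

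A submanifold $U\subseteq N$ is \emph{transverse} to $\xi=(\mH,\Phi)$ if $\Phi|_{TU}$ is surjective. It then inherits a formal foliation $\xi|_U$. A compactly supported homotopy of $\xi|_U$, or a family of such homotopies, extends to $N$ keeping $U$ transverse, with support arbitrarily near the given one. Formal foliations can also be pulled back by submersions.

We use two $h$-principles. The first is due to Thurston \cite{Th}; see also \cite{EM98}.

\begin{thm}\label{thm:T}
Let $\xi$ be a formal foliation of codimension $q\ge2$ on $N$. Suppose that it is a foliation near a closed set $C\supseteq\partial N$ with relatively compact complement. Then $\xi$ is homotopic to a foliation by a homotopy which is constant near $C$.
\end{thm}

The second is Gromov's theorem on directed embeddings of open manifolds, in the following form.

\begin{lemma}\label{lem:open}
Let $\xi_s$, $s\in[0,1]$, be a homotopy of formal foliations on $N$. Let $U$ be transverse to $\xi_0$, and let $A\subset U$ be a closed submanifold of positive codimension. After reparametrizing $\xi_s$, there are a neighborhood $U_0$ of $A$ in $U$ and an isotopy $i_s:U_0\to N$, starting at the inclusion, such that $i_s$ is transverse to $\xi_s$. The same holds for a family of pairs $(U,A)$ parametrized by a circle.
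\end{lemma}

\begin{proof}
Lift the homotopy to a homotopy $G_s$ of the tangent planes of $U$, with $G_s$ transverse to $\xi_s$. By \cite[Theorem 4.4.1]{EM02}, one can first move $A$ by a diffeotopy of $U$, and then isotope a neighborhood of its image so that the tangent planes stay arbitrarily $C^0$-close to $G_s$. This also holds with parameters, cf.\ \cite[\S2.2]{EM09}. Keep $\xi_0$ fixed during the first stage. The lemma follows because transversality is an open condition.
\end{proof}

By isotopy extension, a path of submanifolds transverse to a path $\xi_s$ can be pulled back to a constant one, after shrinking if necessary. This leaves $\xi_0$ unchanged and changes $\xi_1$ by a diffeomorphism. We do so without further comment.

We also need a way to pass from stable to actual isomorphisms.

\begin{lemma}\label{lem:destab}
Let $W$ be a compact oriented $m$-manifold, $m\ge7$, and let $E$ be a bundle of rank $m$. Suppose given a stable isomorphism between $TW$ and $E$, which is an actual isomorphism near $\partial W$. After connected sums with copies of $S^3\times S^{m-3}$ and $S^4\times S^{m-4}$, with their standard stable framings, it is homotopic relative to $\partial W$ to an actual isomorphism.
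\end{lemma}

\begin{proof}
The space $O/O(m)$ is $(m-1)$-connected. So each component of $W$ has a single obstruction, in the cyclic group $\pi_m(O/O(m))$. For the boundary of a compact domain $\Omega\subset\R^{m+1}$, it is the degree $\chi(\Omega)$ of the Gauss map times a generator. A connected sum with $S^a\times S^{m-a}$ therefore changes it by $\chi(S^a)-\chi(D^{m+1})=(-1)^a$.
\end{proof}

The surgery of Gromov and Lawson can be performed along the leaves only on a transverse submanifold, and a given foliation need not have the closed transversals that a bordism calls for. We deal with this in four steps.
\begin{enumerate}[label=(\roman*)]
\item We construct a thin neck along a compact part of an open transversal of codimension three. Inside it, the foliation can be changed freely.
\item We use such necks to create closed transversals.
\item We decompose a cobordism into round handles, compatibly with its tangential structure.
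\item We carry positivity across each handle.
\end{enumerate}

\subsubsection*{Step 1.}
Let $N$ be a closed $n$-manifold. Let $U\subset N$ be a submanifold of codimension three without boundary, possibly noncompact or empty, with a tubular neighborhood $U\times D^3$. Let $X$ be an $(n-2)$-manifold with $\partial X=U\sqcup U'$. We assume that the complement of a compact subset of $X$ is identified with $(U\setminus K)\times[0,1]$, where $K\subseteq U$ is compact. Put
\begin{equation}\label{eq:NX}
N_X=\big(N\setminus (U\times D^3)\big)\cup (X\times S^2)\cup(U'\times D^3).
\end{equation}
Over $U\setminus K$, we view the last two pieces as a shell and an inner disc of the original $D^3$. Thus $N_X$ is a closed manifold.

Let $\xi$ be a formal foliation on $N$ which is the pull-back of $\xi|_U$ on $U\times D^3$. Let $\eta$ be a formal foliation on $X$. We require that $\eta$ is the pull-back of $\xi|_U$ near $U$ and over $U\setminus K$, and the pull-back of $\eta|_{U'}$ near $U'$. The pull-backs of $\eta$ and $\eta|_{U'}$ to the last two pieces of \eqref{eq:NX} then glue with $\xi$ to a formal foliation $\xi_X$ on $N_X$.

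\begin{prop}\label{prop:neck}
If $\xi$ is a psc foliation, then $\xi_X$ is positive. If moreover $\eta|_{U'}$ is a foliation, the homotopy to a psc foliation can be supported in a compact subset of the interior of $X\times S^2$.
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:T} on $U'$ and then on $X$. After enlarging $K$, we may assume that $\eta$ is a foliation. We construct a psc metric on the leaves of $\xi_X$. Its first part is a cut-off version of the conformal method of \cite{SY}. All curvatures and Laplacians are leafwise, and all constants are independent of the small parameter $\delta$.

Let $g$ be a leafwise metric on $N$ with $k(g)\ge2\sigma>0$, and let $g_U$ be the metric induced on the leaves of $U$. Write $(x,y)\in U\times D^3$. Choose $\chi_0,\dots,\chi_3\in C_c^\infty(U;[0,1])$ with $\chi_0=1$ near $K$ and $\chi_{i+1}=1$ near $\operatorname{supp}\chi_i$. After changing $g$ by a leaf-preserving diffeomorphism, we may assume that, near $\operatorname{supp}\chi_3$, it agrees along $y=0$ with
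\[
g_0=g_U+|\dd y|^2 .
\]
Let $\kappa(y)$ be a cut-off function in $D^3$ equal to $1$ near $0$. Let $\beta(y)$ be a cut-off function on $\R^3$, equal to $1$ for $|y|\le3$ and supported in $|y|<4$.

\smallskip
\emph{(a) Opening a short neck.}
There is a smooth radial function $w>0$ on $\R^3$ such that $\Delta w\le0$ everywhere, $\Delta w<0$ for $|y|\le4$, $|y|w$ is constant for large $|y|$, and
\begin{equation}\label{eq:w}
1+w=c|y|^{-1/2}\qquad(1\le|y|\le3).
\end{equation}
To obtain it, take a nondecreasing function $\Theta(r)\le r^{1/2}/2$ with equality on $[1,3]$, which is a multiple of $r^3$ near $0$, has $\Theta'>0$ on $(0,4]$, and is eventually constant. Set $w=c\int_{|y|}^\infty\Theta(r)r^{-2}\dd r$. Since $\int_3^\infty\Theta(r)r^{-2}\dd r<3^{-1/2}$, one can solve \eqref{eq:w} for $c>0$.

Put $\rho=(|y|^2+\delta^2)^{1/2}$ and
\begin{gather*}
h=\big(1+\chi_2(x)w(y/\delta)\big)^4|\dd y|^2,\\
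g_\delta=g+\chi_2(x)\beta(y/\delta)(g_0-g)+\kappa(y)\big(h-|\dd y|^2\big).
\end{gather*}
For fixed $x$, the three-dimensional metric $h$ has scalar curvature $k(h)\ge0$. Moreover,
\begin{equation}\label{eq:kh}
k(h)\ge c'\delta^{-2}\quad\text{where }\chi_2=1\text{ and }|y|\le4\delta .
\end{equation}
The metrics $g_\delta$ are uniformly equivalent to $g$, and they equal $g$ outside $\operatorname{supp}\chi_2\times D^3$. On this set,
\begin{equation}\label{eq:k}
k(g_\delta)=k(g)+k(h)+O(\delta\rho^{-2}).
\end{equation}
To see this, note that a derivative of $h-|\dd y|^2$ of order $b$ in $y$, and of any order in $x$, is $O(\delta\rho^{-1-b})$. The other correction term is supported in $|y|\le4\delta$, and its corresponding derivatives are $O(\delta^{1-b})$. So the only terms of $k(g_\delta)-k(g)$ which can exceed $O(\delta\rho^{-2})$ are those with two $y$-derivatives falling on $h$. Their coefficients differ by $O(\rho)$ from those for $g_U+h$, and for $g_U+h$ these terms add up to $k(h)$.

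\smallskip
\emph{(b) Removing the error.}
For fixed $x$, let $\psi>0$ be the decaying radial solution of $-\Delta_h\psi=\rho^{-5/2}$ on $\R^3$. With $\omega=1+\chi_2(x)w$, it is given by
\[
\psi=\delta^{-1/2}\int_{|y|/\delta}^\infty\frac{1}{\omega(r)^2r^2}\int_0^r\frac{\omega(t)^6t^2}{(1+t^2)^{5/4}}\,\dd t\,\dd r .
\]
Thus $|\partial_x^a\partial_y^b\psi|\le C\rho^{-1/2-b}$. The metric $g_\delta$ differs from $g_U+h$ by a tensor which is $O(\rho)$ and has bounded first derivatives. In particular, its mixed $xy$-coefficients are $O(\rho)$. It follows that
\begin{align*}
-\Delta_{g_\delta}(\chi_3\kappa\psi)&\ge\chi_3\kappa\big(\rho^{-5/2}-C\rho^{-3/2}\big)-C\rho^{-1/2}\\
&\ge\tfrac12\chi_3\kappa\rho^{-5/2}-C'\rho^{-1/2}.
\end{align*}
Set
\[
\varphi=1+\delta^{3/4}\chi_3\kappa\psi,\qquad L=-\tfrac{4(p-1)}{p-2}\Delta_{g_\delta}+k(g_\delta).
\]
Then $0\le\varphi-1\le C\delta^{1/4}$. Where $\kappa=1$, the term $\delta^{3/4}\rho^{-5/2}$ dominates the error in \eqref{eq:k}. Elsewhere that error is $O(\delta)$. Hence $L\varphi\ge\sigma$ for small $\delta$.

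Now replace $\varphi$ by
\[
\tilde\varphi=1+\big(1-\chi_1(x)\beta(y/\delta)\big)(\varphi-1).
\]
Where the two differ, \eqref{eq:kh} applies and $\Delta_{g_\delta}\tilde\varphi=O(\delta^{-7/4})$. So $L\tilde\varphi>0$ everywhere, and $\tilde\varphi^{4/(p-2)}g_\delta$ is a psc metric. It equals $g_U+h$ on $\{\chi_1=1\}\times\{|y|\le3\delta\}$.

\smallskip
\emph{(c) Inserting $X$.}
Put $\varepsilon=c^2\delta$ and $\tau=\log(|y|/\delta)$. By \eqref{eq:w}, on $\{\chi_1=1\}\times\{0\le\tau\le\log3\}$ our metric is
\[
g_U+\varepsilon^2\dd\tau^2+\varepsilon^2g_{S^2}.
\]
Let $\lambda(\tau)\in[0,1]$ be compactly supported in $(0,\log3)$ and equal to $1$ on an interval $J$. Replace $\varepsilon^2\dd\tau^2$ by $b^2\dd\tau^2$, where $b=\varepsilon^{1-\chi_0(x)\lambda(\tau)}$. The scalar curvature becomes
\[
k(g_U)-2b^{-1}\Delta_{g_U}b+2\varepsilon^{-2}=2\varepsilon^{-2}+O(\log^2\varepsilon).
\]
On $\{\chi_0=1\}\times J\times S^2$, the metric is now $g_U+\dd\tau^2+\varepsilon^2g_{S^2}$.

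Fix a leafwise metric $g_X$ on $X$, independent of $\delta$, which is a product near the boundary and equals $g_U+\dd\tau^2$ near $U$ and over $U\setminus K$. Let $g_{U'}$ be its restriction to $U'$. Replace $(U\times J,g_U+\dd\tau^2)$ by $(X,g_X)$, and replace $(U,g_U)$ by $(U',g_{U'})$ on the part of the tube inside this shell. These replacements take place where $\chi_0=1$, so they only change a fixed factor of a product metric. The scalar curvature changes by $O(1)$ and remains positive. The resulting foliated manifold is $(N_X,\xi_X)$.
\end{proof}

One special case will be used in the next step. Let $\xi$ be a psc foliation, and let $\Lambda$ be a compactly supported homotopy from $\xi|_U$ to another foliation on $U$. View $\Lambda$ as a formal foliation on $X=U\times[0,1]$, with $\Phi$ vanishing on the second factor. Then $N_X=N$. Contracting the path $\Lambda$ gives a homotopy from $\xi$ to $\xi_X$. So Proposition \ref{prop:neck} implies:
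\begin{equation}\label{eq:ext}
\parbox{0.85\textwidth}{$\Lambda$ extends to a homotopy from $\xi$ to a psc foliation, which is transverse to $U$ and supported in an arbitrarily thin tube around a compact part of $U$.}
\end{equation}
That compact part can be taken in any neighborhood of the support of $\Lambda$.

\subsubsection*{Step 2.}
Lemma \ref{lem:open} fails for closed submanifolds if the foliation is kept fixed. The next lemma replaces it. Its proof pleats the submanifold, as in Po\'enaru's folding construction \cite{Po}, and changes the foliation at the turns.

\begin{lemma}\label{lem:closed}
Let $V=S^1\times S\subset N$ be a closed submanifold of codimension three with trivial normal bundle. Let $\xi$ be a positive formal foliation which is transverse to every $S_c=\{c\}\times S$. Then $\xi$ is homotopic to a psc foliation through formal foliations transverse to $V$.
\end{lemma}

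\begin{proof}
Choose a homotopy $\xi_s$ from $\xi_0=\xi$ to a psc foliation $\xi_1$. Let $t\in\R/\Z$ be the coordinate on $S^1$, and let $(r,z_1,z_2)$ be normal coordinates to $V$.

\smallskip
\emph{(a) We arrange that all the submanifolds
\[
U_c=\{t=c,\ z_1=z_2=0\}
\]
are transverse to all $\xi_s$ near $V$.}
By Lemma \ref{lem:open}, we may assume that the hypersurface $H=\{z_2=0\}$ is transverse to all $\xi_s$ near $V$. Apply the parametric form of that lemma inside $H$ to the pairs $(U_c,S_c)$. We obtain embeddings $i_{c,s}$ of a neighborhood of $S_c$ in $U_c$, transverse to $\xi_s|_H$.

For different $c$, their images may intersect. To separate them, let $a_{c,s}$ be the continuous real lift of $c-t\circ i_{c,s}$ with $a_{c,0}=0$. Move $i_{c,s}$ off $H$ to the height $z_2=a_{c,s}/R$. For large $R$, it is still transverse to $\xi_s$, and its image lies in the level set $t+Rz_2=c$. Thus, for each $s$, these maps combine to an embedding of a neighborhood of $V$ in $\{z_1=z_2=0\}$, which is the inclusion for $s=0$. Pulling back gives the claim.

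After rescaling $r$, this transversality holds for $|r|\le1$, and $\xi$ is transverse to every $S_{c,r}=\{c\}\times S\times\{r\}$. For a curve $\zeta$ in the $(t,r)$-annulus, consider $\zeta\times S$. By compactness, there is $\vartheta>0$ such that $\zeta\times S$ is transverse to all $\xi_s$ wherever $\zeta$ makes an angle less than $\vartheta$ with the $r$-axis. Choose an even integer $l$ much larger than $1/\vartheta$, and put
\[
c_i=i/l,\qquad r_i=(-1)^i\tfrac34,\qquad U_i=U_{c_i},\qquad S_i=S_{c_i,r_i}.
\]

\smallskip
\emph{(b) We arrange in addition that every $S_i$ is transverse to all $\xi_s$.}
We will keep $U_i$ transverse, and make no change on the part $|r|\le1/2$ of the annulus times $S$, apart from reparametrizing the homotopy.

Write $\eta_s=\xi_s|_{U_i}$. Let $\chi:U_i\to[0,1]$ vanish near $S_i$ and equal $1$ for $|r-r_i|\ge1/8$. The homotopy $s\mapsto\eta_{s\chi}$ is transverse to $S_i$, and its end $\eta_\chi$ is a foliation for $|r-r_i|\ge1/8$. Apply Theorem \ref{thm:T} first on $S_i$, and then on $U_i$ relative to a neighborhood of $S_i$ and to the set $|r-r_i|\ge1/7$. This continues the homotopy, still transversely to $S_i$, to a foliation $\eta'$. Call the whole path $\tilde\eta$.

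Let $\Lambda$ be the compactly supported path which goes from $\eta_1$ to $\eta_\chi$ by deforming the function $1$ to $\chi$, and then follows $\tilde\eta$ to $\eta'$. By \eqref{eq:ext}, we can continue $\xi_s$ to a new psc foliation so that its restriction to $U_i$ is $\eta_s$ followed by $\Lambda$. This restricted path deforms to $\tilde\eta$, with fixed endpoints and, up to reparametrization, with support in $|r-r_i|\le1/7$. Extend this deformation to a thin neighborhood of that set in $N$. Doing this for each $i$ proves (b).

\smallskip
\emph{(c) The pleated submanifold.}
Let $\zeta$ be a smooth graph over $S^1$ which zigzags between points close to the $(c_i,r_i)$. On $|r|\le1/2$, we make its angle with the $r$-axis less than $\vartheta$. On $|r|\ge1/2$, we make it run $C^1$-close to the lines $t=c_i$, except that it turns in a very small neighborhood of $(c_i,r_i)$.

Then $\zeta\times S$ is transverse to all $\xi_s$. This follows on the three kinds of pieces from the choice of $\vartheta$, the transversality of $U_i$, and the transversality of $S_i$, respectively. Finally, the linear isotopy of graphs from $V$ to $\zeta\times S$ is transverse to $\xi$, because all $S_{c,r}$ are. Following this isotopy by the homotopy $\xi_s$ proves the lemma.
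\end{proof}

\subsubsection*{Step 3.}
We use handles of dimension $n+1$ of the form
\begin{equation}\label{eq:handle}
Q\times D^j\times D^m\times D^3,\quad\text{attached along}\quad Q\times S^{j-1}\times D^m\times D^3,
\end{equation}
of two types:
\begin{enumerate}[label=(\Roman*)]
\item $Q=S^1$, $0\le j\le n-4$ and $m=n-3-j\ge1$;
\item $Q=S^1\times S^1$, $j=n-4$ and $m=0$.
\end{enumerate}
Those of type (I) are the round handles of index $j$ of Asimov \cite{As1}.

Let $\theta$ be the first coordinate on $Q$, and let $(x,z,y)$ be the coordinates on the three discs. We call a vector field \emph{adapted} if it is the collar field between the handles, and equals
\[
-x\partial_x+a(|x|)\big(\partial_\theta+z\partial_z+y\partial_y\big)
\]
on each handle. Here $a$ is positive except on the attaching region, where it vanishes. An adapted field has no zeros. After rounding corners, it is transverse to the levels between the handles.

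The following is a version of Asimov's theorems \cite{As1,As2} with a bound on the indices.

\begin{lemma}\label{lem:round}
Let $W$ be a compact connected oriented cobordism of dimension $n+1\ge9$ from $M_0$ to $M_1$, with $(W,M_1)$ $2$-connected. Let $v$ be a nowhere zero vector field which points inward on $M_0$ and outward on $M_1$. Then $W$ is built from $M_0$ by handles of types \textup{(I)} and \textup{(II)}, and $v$ is homotopic through such fields to an adapted one.
\end{lemma}

\begin{proof}
By \cite{Wa}, $W$ is built from $M_0$ by ordinary handles of index at most $n-2$. Call a $k$-handle \emph{trivial} if attaching it is a boundary connected sum with $S^k\times D^{n+1-k}$.

For $k\ge3$, the complement of an unknotted $S^1\times D^{k-1}$ in $D^k$ is a collar of $\partial D^k$ with a trivial $(k-2)$-handle attached. Cutting the core of a handle in this way gives the first of the following operations. Cutting the cocore gives the second.
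\begin{enumerate}[label=(\Alph*)]
\item A $k$-handle with $k\ge3$ is a trivial $(k-2)$-handle followed by a round handle of index $k-1$.
\item A $k$-handle with $k\le2$ is a round handle of index $k$ followed by a $(k+2)$-handle.
\end{enumerate}
Apply (B) to the $0$- and $1$-handles, and use general position to postpone the resulting $2$- and $3$-handles. After the round handles so obtained, we reach a connected level $N$. The remaining handles have index between $2$ and $n-2$.

Apply (B) once to each remaining $2$-handle. Then apply (A) repeatedly. We are left with round handles of index between $2$ and $n-3$, and with trivial handles of index $1$ and $2$. All levels above $N$ are connected, so the trivial handles can be moved down to disjoint balls of $N$. Since $v$ has no zeros, $\chi(W,M_0)=0$. So there are equally many trivial handles of each index. By the fundamental lemma of \cite{As1}, a $1$-handle and a $2$-handle attached disjointly to a connected level form a round $1$-handle. Thus $W$ consists of round handles of index at most $n-3$.

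Applying (A) to the factor $D^{n-3}$ turns a round handle of index $n-3$ into one of index $n-5$ followed by a handle of type (II). This gives a decomposition of the required kind. Let $v'$ be an adapted field, equal to $v$ on $\partial W$.

The fields $v$ and $v'$ differ by a primary obstruction in $H^n(W,\partial W;\Z)=H_1(W;\Z)$. If this vanishes, there is a secondary obstruction in $H^{n+1}(W,\partial W;\Z_2)$. We remove both by adding handles.

Let $C\subset M_1$ be a circle, and let $S^1\times D^{n-1}\times[0,1]$ be a tube over it in the outgoing collar, with collar coordinate $s$. Take a Morse function $f$ on $D^{n-1}\times[0,1]$, equal to $s$ near the boundary, with exactly one canceling pair of critical points, of indices $1$ and $2$. Replace $\partial_s$ in the tube by $\nabla f+e\,\partial_\theta$, where $e$ is compactly supported and has opposite signs at the two critical points. The new field is homotopic to one adapted to two additional round handles, of indices $1$ and $2$.

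On a normal disc to $C$, the direction $\partial_\theta$ is taken exactly once, nondegenerately. Hence the primary obstruction changes by $\pm[C]$. Since $\pi_1(M_1)\to\pi_1(W)$ is onto, we can make it zero. Next take $C$ to be a small planar circle. The modified field is then equivariant under rotations of the plane of $C$. The preimage of $-\partial_s$ is a circle whose framing is the standard one twisted by one full rotation. So the modification represents the generator of $\pi_{n+1}(S^n)$, and it removes the secondary obstruction.
\end{proof}

\subsubsection*{Step 4.}
Let $\xi=(\mH,\Phi)$ be a formal foliation of codimension $q$ on a cobordism $W$, with $\Phi(v)=0$ for a nowhere zero field $v$. We regard $\Phi$ as a surjection $TW/v\to\nu$. Every hypersurface transverse to $v$ is transverse to $\xi$. A homotopy of $\xi$ through such formal foliations induces homotopies on these hypersurfaces.

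\begin{lemma}\label{lem:step}
Let $W$ be $N\times[0,1]$ with one handle \eqref{eq:handle} attached, and let $N'$ be its outgoing boundary. Let $v$ be adapted and $\Phi(v)=0$. If $N$ is empty or $\xi|_N$ is positive, then $\xi|_{N'}$ is positive.
\end{lemma}

\begin{proof}
Put $A=Q\times S^{j-1}\subset N$. Let $U=A\times\operatorname{int}(2D^m)$ be a slight enlargement of the part $y=0$ of the attaching region. Set
\[
X=(U\times[0,1])\cup(Q\times D^j\times D^m)\subset W .
\]
The field $v$ is tangent to $X$.

Along the core $(A\times[0,1])\cup(Q\times D^j)$, the three fields $\partial_{y_i}$ are independent modulo $v$. For type (II), so are these together with $\partial_t$, where $t$ is the second coordinate on $Q$. In the space of surjections $\R^n\to\R^q$, the subspace of those vanishing on $r$ given independent vectors forms a $(p-r)$-connected pair. Here $r\le4$, $p\ge6$, and the core is homotopy equivalent to $Q$, which has dimension at most $2$. We may therefore deform $\Phi$ so that it vanishes on these fields along the core.

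Now $U$ is transverse to $\xi|_N$ near $A$. For type (II), even the slices $t=\mathrm{const}$ of $U=A$ are transverse. Apply Lemma \ref{lem:open} for type (I), and Lemma \ref{lem:closed} for type (II). We obtain a homotopy from $\xi|_N$ to a psc foliation which keeps $U$ transverse near $A$. Insert this homotopy in the collar of $N$, and shrink the handle. Then $\xi|_N$ is a psc foliation and $X$ is transverse to $\xi$. After an isotopy fixing $U$, the discs $\{\mathrm{pt}\}\times D^3$ over $U$ lie in leaves.

After a further homotopy, $\xi$ is the pull-back of $\xi|_N$ on $N\times[0,1]$, and the pull-back of $\eta=\xi|_X$ on the handle. Indeed, these pull-backs annihilate $v$, and $W$ deformation retracts onto the union of $N$ and the core. We also make $\eta$ a product near the outgoing boundary $U'$ of $X$. Since
\[
\partial(D^m\times D^3)=(D^m\times S^2)\cup(S^{m-1}\times D^3),
\]
the manifold $N'$ is the manifold $N_X$ of \eqref{eq:NX}. The identification moves points of the product part only along $[0,1]$ and along $D^3$, where $\xi$ is constant. So it carries $\xi|_{N'}$ to $(\xi|_N)_X$. This is positive by Proposition \ref{prop:neck}.
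\end{proof}

We now prove Theorem \ref{thm:bord}. Let $f:W\to B$ be a bordism from $M_0$ to $M_1$. Since $M_1\to B$ is $2$-connected, surgeries in the interior make $(W,M_1)$ $2$-connected; see \cite[\S6]{EF}. By Lemma \ref{lem:destab}, we may also assume that
\[
TW\cong\R\oplus f^*\gamma\oplus f^*\nu,
\]
extending the given structures, where $\R$ points inward on $M_0$ and outward on $M_1$. The connected sums used there preserve $2$-connectivity.

The summand $\R$ gives a vector field $v$, and the projection to $f^*\nu$ gives a formal foliation with $\Phi(v)=0$. Deform $v$ to an adapted field by Lemma \ref{lem:round}, and lift this deformation to $\Phi$. The formal foliations on the boundary change only by homotopies. Applying Lemma \ref{lem:step} to the handles in order shows that the formal foliation of $M_1$ is positive. \qed

\section{Proof of Theorem \ref{thm:hom}}\label{sec:hom}

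We treat the two cases together, with the following notation.
\[
\begin{array}{c|ccccc}
 &\theta&d&Z&G&Y\\ \hline
\text{(i)}&\Spin&8&\HP^2&\mathrm{PSp}(3)&\HP^2\#(S^3\times S^5)\\
\text{(ii)}&\SO&4&\CP^2&\mathrm{PU}(3)\rtimes\Z_2&\CP^2\#(S^1\times S^3)
\end{array}
\]
In both cases $p\ge q+2d$. The manifolds $Y$ and $Z$ are $d$-dimensional $\theta$-manifolds with psc metrics, and $G$ acts on $Z$ by isometries. The vertical tangent bundle of the universal $Z$-bundle over $BG$ has a $\theta$-structure. The essential property of $Y$ is
\begin{equation}\label{eq:chi}
\chi(Y)=1 .
\end{equation}

A foliation on the base of a $Z$-bundle pulls back to a psc foliation, but the base supplied by bordism theory need not have any foliation of codimension $q$. We correct this with $Y$, in three steps.
\begin{enumerate}[label=(\roman*)]
\item We represent the ordinary bordism class of $M$ by a $Z$-bundle.
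\item We show that, modulo products with $Y$, the bordism group of Theorem \ref{thm:bord} is the ordinary one.
\item We glue a $Z$-bundle to a product with $Y$, and foliate the result.
\end{enumerate}

\subsubsection*{Step 1.}
A map $N\to P\times BG$ determines a $Z$-bundle $E_N\to N$, and hence a transfer
\begin{equation}\label{eq:tr}
\Omega^\theta_{n-d}(P\times BG)\longrightarrow\Omega^\theta_n(P).
\end{equation}
We claim that $[M,u]$ lies in its image.

In case (ii), $\Omega^{\SO}_*(P)$ is a free $\Omega_*^{\SO}$-module on lifts of a basis of $H_*(P;\Z)$, because this homology is torsion-free \cite{CF}. So $[M,u]$ is a sum of products of classes of $P$ with closed oriented manifolds of positive dimension. By F\"uhring's theorem \cite[Theorem 1.1]{Fu}, each such manifold is bordant to a $\CP^2$-bundle with structure group $G$.

In case (i), Stolz \cite{St94} shows that, after localization at $2$, the image of \eqref{eq:tr} is the kernel of $\Omega_n^{\Spin}(P)\to ko_n(P)$. After inverting $2$, the modules $\Omega^{\Spin}_*(P)$ and $ko_*(P)$ are free on corresponding bases. So the kernel is then generated by products with elements of $\ker\alpha$. These elements are represented by $\HP^2$-bundles with structure group $G$ \cite{St92,KS}. Thus both an odd multiple and a $2$-power multiple of $[M,u]$ lie in the image, and the claim follows.

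\subsubsection*{Step 2.}
Let $\nu$ be the normal bundle of the Haefliger structure on $P$. In case (ii), put $B_k=P\times B\SO(k)$. In case (i), let $B_k$ be the homotopy fiber of
\[
w_2(\gamma_k\oplus\nu):P\times B\SO(k)\to K(\Z_2,2).
\]
In both cases $B_k$ is the sphere bundle of $\gamma_{k+1}$ over $B_{k+1}$, up to homotopy.

Let $T_k$ be the Thom spectrum of the rank zero virtual bundle $\R^{k+q}-(\gamma_k\oplus\nu)$ over $B_k$, cf.\ \cite{GMTW}. Elements of $\pi_m(T_k)$ are represented by closed $m$-manifolds with a map to $B_k$ and a stable isomorphism of the tangent bundle with $\gamma_k\oplus\nu$. We call these \emph{$T_k$-manifolds}. In particular,
\[
\pi_n(T_p)=\Omega_n(B_p;\gamma_p\oplus\nu),\qquad \pi_m(T_\infty)=\Omega^\theta_m(P).
\]

The product with $Y$, with $\gamma_k=\gamma_{k-d}\oplus TY$, defines maps $\Sigma^dT_{k-d}\to T_k$ which are compatible as $k$ increases. Denote their cofibers by $T_k/Y$. An element of $\pi_m(T_k/Y)$ is represented by a pair $(N,A)$. Here $A$ is a closed $T_{k-d}$-manifold, and $N$ is a compact $m$-dimensional $T_k$-manifold with $\partial N=Y\times A$.

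\begin{lemma}\label{lem:stable}
The map $\pi_m(T_k/Y)\to\pi_m(T_\infty/Y)$ is bijective for $m\le2k-d+1$. The same is true with $P$ replaced by $P\times BG$.
\end{lemma}

\begin{proof}
Let $l\ge k$. The cofiber of $T_l/Y\to T_{l+1}/Y$ is the cofiber of
\begin{equation}\label{eq:rel}
\Sigma^d(T_{l-d+1}/T_{l-d})\longrightarrow T_{l+1}/T_l .
\end{equation}
Under the Thom isomorphisms, \eqref{eq:rel} acts in cohomology by pull-back along
\[
(B_{l-d+1},B_{l-d})\times Y\to(B_{l+1},B_l),
\]
followed by integration over $Y$. The group $H^*(B_{l+1},B_l)$ consists of the multiples of the Thom class of $\gamma_{l+1}$. This class pulls back to the product of the Thom class of $\gamma_{l-d+1}$ and the Euler class of $TY$.

As in the Becker--Gottlieb transfer, it follows that \eqref{eq:rel} induces in degree $i$, with any coefficients, $\chi(Y)$ times the restriction
\[
H^{i-l-1}(B_{l+1})\to H^{i-l-1}(B_{l-d+1}).
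\]
The map $B_{l-d+1}\to B_{l+1}$ is $(l-d+1)$-connected. By \eqref{eq:chi}, the cofiber of \eqref{eq:rel} has no homology in degrees at most $2l-d+2$. So the cofiber of $T_k/Y\to T_\infty/Y$ has no homology in degrees at most $2k-d+2$. It is connective, and the Hurewicz theorem gives the lemma. Nothing about $P$ was used.
\end{proof}

\subsubsection*{Step 3.}
The formal foliation $\xi$ gives $M$ a $B_p$-structure, and $M\to B_p$ is $2$-connected. In case (i), this holds because the fiber $B\Spin(p)$ of $B_p\to P$ is $2$-connected. In case (ii), it holds because $\nu$ is trivial on any sphere in the kernel of $\pi_2(u)$, so that $w_2(\ker\Phi)=w_2(M)$ on such spheres. By Theorem \ref{thm:bord}, it suffices to represent $[M]\in\pi_n(T_p)$ by a $B_p$-structure whose formal foliation is positive.

By Step 1, $[M,u]$ is the transfer of a class in $\Omega^\theta_{n-d}(P\times BG)$. Since $p\ge q+2d$, we have
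\[
n-d\le2(p-d)-d+1 .
\]
By Lemma \ref{lem:stable} for $P\times BG$, the image of that class modulo $Y$ is represented by a pair $(N_1,A)$. Here $N_1$ is a $T_{p-d}$-manifold, $A$ is a $T_{p-2d}$-manifold, both carry compatible maps to $BG$, and $\partial N_1=Y\times A$.

Add the vertical tangent bundle to $\gamma$. Then $(E_{N_1},E_A)$ defines a class in $\pi_n(T_p/Y)$. This class and $[M]$ have the same image in $\pi_n(T_\infty/Y)$, so they are equal by Lemma \ref{lem:stable}. Hence there is a compact $T_{p-d}$-manifold $N_2$ with boundary $E_A$ such that
\begin{equation}\label{eq:M0}
M_0=E_{N_1}\cup_{Y\times E_A}(Y\times N_2)
\end{equation}
represents $[M]$ in $\pi_n(T_p)$. If $M_0$ is empty, we are done.

The bundle $\gamma_{p-2d}\oplus\nu$ over $A$ has rank $\dim A+1$. So the stable isomorphism can be made an actual one on $A\times\R$. This gives actual isomorphisms on the collars $Y\times A\times\R$ of $N_1$ and $E_A\times\R$ of $N_2$. By Lemma \ref{lem:destab}, they extend over $N_1$ and $N_2$ after connected sums which do not change the class of \eqref{eq:M0}. We obtain a $B_p$-structure on $M_0$. Its formal foliation is pulled back from $N_1$ on the first piece, from $N_2$ on the second, and from $A\times\R$ on their common collar.

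The formal foliation on the open manifold $A\times\R$ is homotopic to a foliation \cite{Ha}. Extend this homotopy to $N_1$ and $N_2$. Then apply Theorem \ref{thm:T} to each of them, relative to the collar. The pull-backs glue to a foliation on $M_0$ in the given homotopy class.

To construct the metric, we shrink the two fibers at varying rates, as in \cite{CG}. Choose a leafwise metric $g_A$ on $A\times\R$, and a $G$-connection over $N_1$ which is pulled back from $A$ on the collar. The connection allows us to add the fiber metric $g_Z$ to metrics on the base. Choose leafwise metrics $g_1$ on $N_1$ and $g_2$ on $N_2$ which equal $g_A+g_Y$ and $g_A+g_Z$ on the respective collars.

Let $a,b:\R\to[0,1]$ be smooth functions of the collar coordinate with $\max(a,b)=1$. Let $(a,b)=(0,1)$ at the end facing $N_1$, and $(a,b)=(1,0)$ at the other end. Define
\[
g_\varepsilon=
\begin{cases}
g_1+\varepsilon^2g_Z&\text{on $E_{N_1}$, outside the collar},\\
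g_A+\varepsilon^{2a}g_Y+\varepsilon^{2b}g_Z&\text{on the collar},\\
g_2+\varepsilon^2g_Y&\text{on $Y\times N_2$, outside the collar}.
\end{cases}
\]
We apply O'Neill's formula on each leaf. At every point, a fiber of positive scalar curvature is scaled by $\varepsilon$, and it contributes at least $c\varepsilon^{-2}$. The base and the connection contribute $O(1)$. The derivatives of $a$ and $b$ contribute $O(\log^2\varepsilon)$. Therefore
\[
k(g_\varepsilon)\ge c\varepsilon^{-2}-C\log^2\varepsilon>0
\]
for small $\varepsilon$. So the formal foliation of $M_0$ is positive, and Theorem \ref{thm:bord} shows that $\xi$ is positive. \qed

\end{document}
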